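\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{The order of the uniqueness threshold in low-intensity Poisson-Voronoi percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small {\bf Abstract:} We determine, up to constant factors, the uniqueness threshold of Poisson-Voronoi percolation of low intensity $\lambda$ on every symmetric space of non-compact type. In rank at least two it has order $(\log\frac1\lambda)^{-m}(\log\log\frac1\lambda)^{-1}$, where $m$ is the number of reflections in the Weyl group. In rank one it stays bounded away from zero. The proof uses neither property~(T) nor the ideal Poisson-Voronoi tessellation.

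The same method gives the order of the critical probability in higher rank. It also shows that all of these spaces have a non-uniqueness phase at low intensity.}
\end{quote}

\section{Introduction}

Let $X$ be the symmetric space of a non-compact connected semisimple real Lie group $G$. Sample a Poisson point process of intensity $\lambda\vol$ on $X$, and paint its Voronoi cells independently, black with probability $p$ and white otherwise. The black region $\omega=\omega_p^{(\lambda)}$ is \emph{Poisson-Voronoi percolation}, and its path components are the \emph{clusters}. We are concerned with the \emph{uniqueness threshold}
\[
p_u(\lambda):=\inf\big\{p:\PP\big(\omega_p^{(\lambda)}\text{ has exactly one unbounded cluster}\big)>0\big\}.
\]

Greb\'ik and Recke \cite[Theorem 1.1]{GR25}, building on work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW23}, discovered that $p_u(\lambda)\to0$ as $\lambda\to0$ if $G$ has higher rank and property~(T). D'Achille, Greb\'ik, Khezeli, Recke and Wilkens \cite{DGKRW25} reached the same conclusion for products of symmetric spaces, where property~(T) may fail. Both results are qualitative. In the other direction, $p_u(\lambda)\to1$ in the hyperbolic plane by Benjamini and Schramm \cite{BS01}, and Irlbeck and M\"uller \cite{IM26} proved that $\inf_\lambda p_u(\lambda)>0$ in the real hyperbolic spaces $\mathbb H^d$, $d\ge3$.

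Our main result identifies the order of $p_u(\lambda)$ for every $X$. Write $r$ for the rank of $X$ and $m$ for the number of reflections in its Weyl group, which is the number of indivisible positive restricted roots.

\begin{theorem}[Order of the uniqueness threshold]\label{main}
Let $X$ be the symmetric space of a non-compact connected semisimple real Lie group. There are $c,C,\lambda_0>0$, depending only on $X$, such that the following hold for $0<\lambda\le\lambda_0$.
\begin{itemize}
\item[(i)] If $r\ge2$, then
\[
\frac{c}{(\log\frac1\lambda)^{m}\,\log\log\frac1\lambda}\ \le\ p_u(\lambda)\ \le\ \frac{C}{(\log\frac1\lambda)^{m}\,\log\log\frac1\lambda}.
\]
\item[(ii)] If $r=1$, then $p_u(\lambda)\ge c$.
\end{itemize}
In particular, $p_u(\lambda)\to0$ as $\lambda\to0$ if and only if $X$ has higher rank.
\end{theorem}

For example, $m=n(n-1)/2$ for $G=\mathrm{SL}_n(\mathbb R)$, and $m=k$ for a product of $k$ rank one spaces, whatever their dimensions. For real hyperbolic spaces, part (ii) is due to \cite{BS01,IM26}. We give a short and different proof, which also covers the complex, quaternionic and octonionic cases.

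\subsection{Applications to the non-uniqueness phase}
Let $p_c(\lambda)$ be the infimum of those $p$ for which an unbounded cluster exists with positive probability. Hansen and M\"uller \cite{HM24} showed that $p_c(\lambda)\sim\pi\lambda/3$ in the hyperbolic plane. Below, $\lesssim$ and $\asymp$ hide positive constants that depend only on $X$.

\begin{theorem}[Order of the critical probability]\label{main:pc}
For small $\lambda$, we have $p_c(\lambda)\lesssim\lambda$ if $r=1$, and
\[
p_c(\lambda)\asymp\frac{\lambda\,(\log\frac1\lambda)^{(r-1)/2}}{(\log\log\frac1\lambda)^2}\qquad\text{if }r\ge2.
\]
\end{theorem}

Comparing the two theorems answers, for symmetric spaces at low intensity, a question from \cite[Section 10]{GR25}.

\begin{corollary}[Non-uniqueness phase]
For every $X$ as above, $p_c(\lambda)<p_u(\lambda)$ for all sufficiently small $\lambda$.
\end{corollary}

\subsection{Strategy of proof of Theorem \ref{main}}
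Put $L:=\log\frac1\lambda$, and let $V(R)$ be the volume of a ball of radius $R$. In higher rank, the midpoint of two nuclei can be moved a distance of order $\sqrt L$ inside a flat while its distance to them changes only by a constant. This gives polynomially many chances to find an empty ball that joins their cells, a quantitative counterpart of the unbounded walls of \cite{FMW23}. So cells typically touch when their nuclei are within distance $2R$, where $\lambda V(R)\asymp\log L$. Convolution with a ball of radius $2R$ has norm $\Lambda(2R)\asymp R^mV(R)$ on $L^2(X)$. We show that uniqueness sets in when $p\lambda\Lambda(2R)$ has order one.

\head{The lower bound.} We count paths weighted by the square root of the modular function of the Iwasawa group. Such weights go back to Hutchcroft \cite{H20}, and Dickson \cite{D24} used the spherical transform to prove non-uniqueness in hyperbolic random connection models. Long Delaunay edges come with empty balls that may overlap. As in \cite{IM26}, we deal with this by shortcutting paths. The geometric input is that balls of radius $R$ whose centers are $C\log R$ apart have a union of nearly additive volume.

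\head{The upper bound.} We construct an infinite black path in a slab between two horospheres. Its steps make up a fixed fraction of $\Lambda(2R)$, and they descend in a rank one subspace, so paths that split never meet again. A second moment argument in the style of Lyons \cite{L89} then applies. An amenable group acts cocompactly on the slab, so the Burton--Keane argument \cite{BK89} gives uniqueness there, and this implies long-range order on $X$. Reaching $p_u$ through an amenable subgroup is an idea of Hutchcroft and Pan \cite{HP24}.

\head{Rank one.} Here we use a recursion over scales, modeled on Gou\'er\'e's treatment of multiscale Boolean percolation \cite{G09}.

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and lists the results we quote. The lower bounds in higher rank are proved in Section \ref{sec:lower}. Section \ref{sec:paths} gives a criterion for infinite paths and completes the proof of Theorem \ref{main:pc}. Section \ref{sec:steps} constructs the steps used in the slab, and Section \ref{sec:LRO} completes the proof of Theorem \ref{main}(i). Rank one is treated in Section \ref{sec:rankone}, and Section \ref{sec:closing} contains open questions.

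\section{Symmetric spaces and the percolation model}\label{sec:prelim}

In this section, we collect the background. Constants $c,C$ are positive, may change from line to line, and depend only on $X$ unless stated otherwise. We write $\B_T(x)$ for open balls and $\B_T:=\B_T(o)$, where $o$ is the base point.

\subsection{Iwasawa coordinates and spherical functions}
Our reference is \cite[Chapters I and IV]{H84}. As in \cite{GR25}, the metric $d$ comes from the Killing form. We may take $G$ to be the identity component of the isometry group, so that the stabilizer $K$ of $o$ is compact and connected. Let $G=NAK$ be an Iwasawa decomposition, let $\fa$ be the Lie algebra of $A$, identified with its dual, and let $W$ be the Weyl group. Let $\Sigma_0^+$ be the set of indivisible positive roots, and let $\rho$ be half the sum of all positive roots, counted with multiplicity. The vector $\hat\rho:=\rho/|\rho|$ lies in the open Weyl chamber $\fa^+$, and $\rho$ is a combination of the simple roots with strictly positive coefficients.

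We identify $X$ with the group $S=NA$, and $o$ with its identity, so that $d$ and $\vol$ are left-invariant. For $x=ne^H$ put $H(x):=H$ and $h(x):=\rho(H)$. Then $H\colon S\to\fa$ is a $1$-Lipschitz homomorphism, and $d\vol=e^{-2\rho(H)}\,dn\,dH$.

For $\nu\in\fa$, the spherical function is $\varphi_\nu(x)=\int_Ke^{(i\nu+\rho)(H(kx))}\,dk$. Put $\Xi:=\varphi_0$. We have $|\varphi_\nu|\le\Xi$, $\varphi_{w\nu}=\varphi_\nu$ for $w\in W$, and $\varphi_{-\nu}(x)=\varphi_\nu(x^{-1})$. By Anker \cite{A87},
\begin{equation}\label{eq:Anker}
\Xi(e^\mu)\asymp e^{-\rho(\mu)}\prod_{\alpha\in\Sigma_0^+}(1+\alpha(\mu)),\qquad\mu\in\overline{\fa^+}.
\end{equation}
In polar coordinates $x=ke^\mu o$, the volume has density $\lesssim e^{2\rho(\mu)}$, and $\asymp e^{2\rho(\mu)}$ at distance at least $1$ from the walls. Laplace's method therefore gives, for $T\ge1$,
\begin{equation}\label{eq:growth}
V(T):=\vol(\B_T)\asymp T^{\frac{r-1}2}e^{2|\rho|T},\qquad
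\Lambda(T):=\int_{\B_T}e^{h}=\int_{\B_T}\Xi\asymp T^{m+\frac{r-1}2}e^{|\rho|T}.
\end{equation}
It also shows that the last integral concentrates on $\mu=T\hat\rho+o(T)$ as $T\to\infty$. From \eqref{eq:growth} we get
\begin{equation}\label{eq:double}
\Lambda(2R)\asymp R^mV(R),\qquad V(2R)\asymp R^{-\frac{r-1}2}V(R)^2.
\end{equation}
Applying spherical inversion and the Plancherel formula to $\mathbf 1_{\B_R}*\mathbf 1_{\B_R}$, and using $|\varphi_\nu|\le\Xi$, gives
\begin{equation}\label{eq:overlap}
\vol(\B_R(x)\cap\B_R(y))\le V(R)\,\Xi(x^{-1}y)\lesssim V(R)e^{-c\,d(x,y)}.
\end{equation}

Fix a compact symmetric neighborhood $N_1$ of the identity in $N$ with $N_1\subset\B_1$. For $T\ge4$, define
\begin{equation}\label{eq:bulk}
\mathcal D_T:=N_1\exp\big\{v-\tau\hat\rho:\ T-3\le\tau\le T-2,\ v\perp\rho,\ |v|\le\sqrt T\big\}.
\end{equation}
Since $(T-2)^2+T<(T-1)^2$, we have $\mathcal D_T\subset\B_T$. The formula for $d\vol$ gives $\vol(\mathcal D_T)\asymp V(T)$.

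\subsection{Rank one subspaces}\label{sec:levi}
Fix a simple root $\alpha$. We recall the horospherical decomposition attached to it, see \cite[Section I.1]{BJ06}. Put $H_\alpha:=\alpha/|\alpha|^2$ and $Q:=\dim\fg_\alpha+2\dim\fg_{2\alpha}$, so that $\rho(H_\alpha)=Q/2$. Let $N'$ be the normal subgroup of $N$ corresponding to the positive roots other than $\alpha$ and $2\alpha$. Each $x\in S$ has a unique expression
\[
x=n'e^Zx_\alpha,\qquad x_\alpha=\exp(\chi+\zeta)\,e^{sH_\alpha},
\]
with $n'\in N'$, $Z\in\ker\alpha$, $\chi\in\fg_\alpha$, $\zeta\in\fg_{2\alpha}$ and $s\in\mathbb R$. We regard $Z,\chi,\zeta,s$ as functions of $x$. They satisfy
\begin{equation}\label{eq:cocycle}
h=\rho(Z)+\tfrac Q2s,\qquad s(xy)=s(x)+s(y),\qquad\chi(xy)=\chi(x)+e^{s(x)}\chi(y).
\end{equation}
The points $x_\alpha$ form a totally geodesic rank one symmetric space $X_\alpha$, with volume $dx_\alpha=e^{-Qs}\,d\chi\,d\zeta\,ds$, and $d\vol=e^{-2\rho(Z)}\,dn'\,dZ\,dx_\alpha$. The points $e^Zx_\alpha$ form a totally geodesic copy of $\ker\alpha\times X_\alpha$, and $x\mapsto e^Zx_\alpha$ is $1$-Lipschitz. There is a subgroup $K_\alpha\subset K$ that is transitive on the spheres about $o$ in $X_\alpha$, commutes with every $e^Z$, and normalizes $N'$, preserving its Haar measure.

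Put $\ell(x):=|\alpha|\,d(o,x_\alpha)$. Then $\ell\ge|s|$, and the distance formula in rank one (see \cite[Section 2]{ADY96}) gives
\begin{equation}\label{eq:dist}
e^\ell\asymp e^s+e^{-s}\big(1+|\chi|^2+|\zeta|\big).
\end{equation}

\subsection{The percolation model}
The black and the white nuclei form independent Poisson processes $Y^\bullet$ and $Y^\circ$, of intensities $\beta:=p\lambda$ and $(1-p)\lambda$. Thus $\omega=\{z:d(z,Y^\bullet)\le d(z,Y^\circ)\}$. Almost surely the cells are compact, path connected and locally finite \cite[Section 2]{GR25}. We write $x\leftrightarrow y$ if $x$ and $y$ lie in the same cluster.

We use the multivariate Mecke equation and the Harris--FKG inequality \cite[Theorems 4.4 and 20.4]{LP17}. The latter applies to events that are all monotone in one direction in $Y^\bullet$ and all monotone in one direction in $Y^\circ$. The pair $(Y^\bullet,Y^\circ)$ is mixing, hence ergodic, under each closed non-compact subgroup of $G$. Finally, say that there is \emph{long-range order} if $\inf_{x,y\in X}\PP(x\leftrightarrow y)>0$.

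\begin{theorem}[{\cite[Theorem 6.1]{GR25}}]\label{thm:LRO}
For every $X$ as above and every $\lambda>0$, the threshold $p_u(\lambda)$ is the infimum of those $p$ for which there is long-range order.
\end{theorem}

\section{Lower bounds in higher rank}\label{sec:lower}

In this section, we prove the lower bounds in Theorems \ref{main}(i) and \ref{main:pc}. We start with the geometric input.

\begin{lemma}[Separated balls]\label{lm:union}
There are $c_0,C_0>0$ with the following property. If $R$ is large and the points of a finite set $\mathcal Z\subset X$ have mutual distances at least $C_0\log R$, then
\[
\vol\Big(\bigcup_{z\in\mathcal Z}\B_R(z)\Big)\ge c_0\,|\mathcal Z|\,V(R).
\]
\end{lemma}

\begin{proof}
Put $D:=C_0\log R$. It suffices to show, for each $z\in\mathcal Z$, that the sets $z'\mathcal D_R$ with $z'\in\mathcal Z\setminus\{z\}$ cover at most half of the volume of $z\mathcal D_R$. After a translation, $z=o$.

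Suppose that $ne^H\in\mathcal D_R$ is covered, say $ne^H=z'n_1e^{H_1}$ with $n_1e^{H_1}\in\mathcal D_R$. Put $u:=H-H_1$. Then $ne^u=z'n_1$, so $d(ne^u,z')\le1$. Moreover,
\begin{equation}\label{eq:u}
D-2\le|u|\le3\sqrt R,\qquad|\rho(u)|\le|\rho|.
\end{equation}
Choose $O(R^{r/2})$ vectors $u_0$ satisfying \eqref{eq:u} such that every solution of \eqref{eq:u} is within distance $1$ of one of them. Then $n$ belongs to one of the sets
\[
E(u_0):=\{n\in N_1:d(ne^{u_0},\mathcal Z)\le2\}.
\]
We show that each $E(u_0)$ has Haar measure $O(e^{-c_2D})$, where $c_2>0$ depends only on $X$. For large $C_0$, their union then has at most half the measure of $N_1$, and the lemma follows.

Since $\rho$ is a strictly positive combination of the simple roots, \eqref{eq:u} forces $\alpha(u_0)\le-c_1D$ for some simple root $\alpha$, where $c_1>0$ depends only on $X$. By \eqref{eq:dist} we can fix $\xi\in\fg_\alpha$ with $4<d(o,\exp(j\xi))\le C\log(2|j|)$ for all integers $j\ne0$. For a small constant $c_2<c_1$ and $0\le j\le e^{c_2D}$, put
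\[
y_j:=e^{u_0}\exp(j\xi)e^{-u_0}=\exp\big(je^{\alpha(u_0)}\xi\big)\in N_1.
\]
Suppose that $ny_i=\tilde ny_j$ with $n,\tilde n\in E(u_0)$ and $i\ne j$. Then
\[
d(ne^{u_0},\tilde ne^{u_0})=d\big(o,\exp((i-j)\xi)\big)\in(4,D-4).
\]
This is impossible for two points within distance $2$ of the $D$-separated set $\mathcal Z$. So the sets $E(u_0)y_j$ are disjoint subsets of $N_1N_1$. They have equal measure because $N$ is unimodular, and this gives the required bound.
\end{proof}

To treat both thresholds at once, write $\Lambda_0:=V$ and $\Lambda_1:=\Lambda$. Since $h$ is a homomorphism,
\begin{equation}\label{eq:mean}
\int_{\B_T(x)}e^{\theta h}=\Lambda_\theta(T)\,e^{\theta h(x)},\qquad\theta\in\{0,1\}.
\end{equation}

\begin{proposition}[Weighted path counting]\label{pr:count}
There is a constant $\Theta$ with the following property. Let $\lambda$ be small, define $R$ by $\lambda V(R)=\Theta\log L$, and let $\theta\in\{0,1\}$. If $p\le\frac12$ and $\beta\Lambda_\theta(2R+2)\le\frac14$, then for every $T>0$,
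\begin{equation}\label{eq:sum}
\EE\sum_{x\in Y^\bullet\cap\B_T}\ \sum_{y\in Y^\bullet,\ y\leftrightarrow x}e^{\theta h(y)}<\infty.
\end{equation}
\end{proposition}

\begin{proof}
For fixed $\Theta$ we have $R\sim L/(2|\rho|)$ as $\lambda\to0$, so the constants below do not depend on $\Theta$. Put $D:=C_0\log R$ and fix a maximal $1$-separated set $\mathcal N\subset X$. Call $z\in\mathcal N$ a \emph{hole} if $\B_R(z)$ contains no white point. Form a graph whose vertices are the black points and the holes, by joining
\begin{itemize}
\item[--] two black points at distance at most $2R+2$,
\item[--] a black point and a hole at distance at most $R+2$,
\item[--] two holes at distance at most $D$.
\end{itemize}

Black points in the same cluster are connected in this graph. To see this, it is enough to consider black points $x,y$ whose cells share a point $w$. The ball about $w$ of radius $d(w,x)=d(w,y)$ contains no nucleus. If this radius is at most $R+1$, then $x$ and $y$ are adjacent. Otherwise, remove from the curve $[x,w]\cup[w,y]$ its initial and final pieces of length $R+1$. Each remaining point is the center of an empty ball of radius $R+1$. Hence all points of $\mathcal N$ within distance $1$ of the remaining curve are holes, and they connect $x$ to $y$.

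We bound \eqref{eq:sum} by summing over shortest paths of the graph. If a shortest path contains $j$ holes, then either those in even positions or those in odd positions form a $D$-separated set of size at least $j/2$. By Lemma \ref{lm:union}, any $j$ given points of $\mathcal N$ with this property are all holes with probability at most
\[
\exp\Big(-\frac\lambda2\cdot c_0\,\frac j2\,V(R)\Big)=\eps^j,\qquad\eps:=L^{-c_0\Theta/4}.
\]
The holes are independent of $Y^\bullet$. By the Mecke equation, we may therefore integrate each black vertex against $\beta\vol$, and sum each hole over $\mathcal N$ with weight $\eps$.

Cut the path at its black vertices and integrate the pieces successively, starting from the end. We use \eqref{eq:mean} and its consequence
\[
\sum_{z\in\mathcal N,\ d(x,z)\le t}e^{\theta h(z)}\le C\Lambda_\theta(t+1)\,e^{\theta h(x)}.
\]
A piece without holes contributes the factor $\beta\Lambda_\theta(2R+2)$. By \eqref{eq:growth}, a piece with $i\ge1$ holes contributes at most
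\[
\eps^i\cdot C\Lambda_\theta(R+3)\cdot\big(C\Lambda_\theta(D+1)\big)^{i-1}\cdot\beta\Lambda_\theta(R+2)\le(\eps L^{C})^i\,\beta\Lambda_\theta(2R+2).
\]
Choose $\Theta$ so that $\eps L^C\le\frac12$. Summed over $i\ge0$, each piece then contributes at most $2\beta\Lambda_\theta(2R+2)\le\frac12$. Summing over the number of pieces bounds \eqref{eq:sum} by $2\beta\Lambda_\theta(T)$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{main}(i) and \ref{main:pc}]
If \eqref{eq:sum} holds with $\theta=0$, then every cluster consists of finitely many cells and is bounded. By \eqref{eq:double},
\[
p_c(\lambda)\gtrsim\frac1{\lambda V(2R)}\asymp\frac{\lambda L^{(r-1)/2}}{(\log L)^2}.
\]

Next, suppose that $\tau:=\inf_z\PP(o\leftrightarrow z)>0$. Choose $T$ so that $\B_T$ is free of nuclei with probability at most $\tau/4$. For every $z$, with probability at least $\tau/2$ there are black points $x\in\B_T$ and $y\in\B_T(z)$ with $x\leftrightarrow y$. Multiply this inequality by $e^{h(z)}$ and integrate over $z$. Since $\int_Xe^h=\infty$, it follows from \eqref{eq:mean} that \eqref{eq:sum} fails for $\theta=1$. Theorem \ref{thm:LRO} and \eqref{eq:double} now give
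\[
p_u(\lambda)\gtrsim\frac1{\lambda\Lambda(2R)}\asymp\frac1{L^m\log L}.\qedhere
\]
\end{proof}

\section{A criterion for infinite paths}\label{sec:paths}

In this section, we develop the tool behind the upper bounds. From here to the end of Section \ref{sec:LRO}, $\lambda$ is small and $R\asymp L$ is defined by
\begin{equation}\label{eq:R}
\lambda V(R)=\tfrac14\log L\quad\text{if }r\ge2,\qquad\lambda V(R)=1\quad\text{if }r=1.
\end{equation}

Call $x,y\in X$ \emph{linked} if some open ball $\B_R(z)$ contains both of them and contains no white point. If $x$ and $y$ are black and linked, then $x\leftrightarrow y$. Indeed, every $w\in[x,z]$ satisfies $d(w,Y^\circ)\ge R-d(w,z)>d(w,x)$, so $[x,z]\subset\omega$, and likewise $[y,z]\subset\omega$. For $\Omega\subset X$, let $\mathcal G_\Omega$ be the graph on $Y^\bullet\cap\Omega$ whose edges are the linked pairs. It is locally finite, and its edges have length less than $2R$.

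\begin{lemma}[Linking probability]\label{lm:link}
If $d(x,y)\le2R-2$, then $x$ and $y$ are linked with probability at least $\frac14$.
\end{lemma}

\begin{proof}
If $r=1$, the ball of radius $R$ about the midpoint has no white point with probability at least $e^{-1}$.

Let $r\ge2$. Take a flat containing $x$ and $y$, and a line in it through their midpoint and orthogonal to $[x,y]$. On this line choose $k:=\lfloor\sqrt R/\log L\rfloor$ points $z_i$, spaced $\log L$ apart and within distance $\sqrt R$ of the midpoint. Since $(R-1)^2+R<R^2$, every $\B_R(z_i)$ contains $x$ and $y$. Let $J$ count those of these balls that have no white point. Then $\EE J\ge kL^{-1/4}\ge1$. By \eqref{eq:overlap}, the intersection of two of the balls has volume at most $1/\lambda$, so $\EE J^2\le\EE J+e(\EE J)^2$. Hence $\PP(J>0)\ge1/(1+e)$.
\end{proof}

\begin{definition}\label{def:step}
A Borel set $\mathcal S\subset\B_{2R-2}$ is a \emph{step set} for the black intensity $\beta$ if there are a simple root $\alpha$ and numbers $a>0$, $\sigma\ge1$ such that, in the coordinates of Section \ref{sec:levi},
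\begin{itemize}
\item[(S1)] $-2\sigma<s\le-\sigma$ and $|\chi|\le a$ on $\mathcal S$;
\item[(S2)] $\beta\vol\{y\in\mathcal S:|\chi(y)-b|\le6ae^{-\sigma}\}\le1$ for every $b\in\fg_\alpha$.
\end{itemize}
\end{definition}

\begin{proposition}[Infinite paths]\label{pr:paths}
Let $\mathcal S$ be a step set and let $\Omega\ni o$ be a Borel subset of $X$. For $x\in\Omega$, let $\mathsf k(x,\cdot)$ be a probability density that vanishes outside $x\mathcal S\cap\Omega$, with $\mathsf k$ jointly measurable. Suppose that for some bounded $g\colon\Omega\to\mathbb R$,
\begin{equation}\label{eq:kernel}
\mathsf k(x,y)\le\frac\beta{11}\,e^{g(y)-g(x)},\qquad x,y\in\Omega.
\end{equation}
Then $\mathcal G_\Omega$ has an infinite component with positive probability.
\end{proposition}

\begin{proof}
For $y\in x\mathcal S$, let $E(x,y)$ be the event that $x$ and $y$ are linked and that no black point lies in
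\[
I(x,y):=\{y'\in x\mathcal S:|\chi(x^{-1}y')-\chi(x^{-1}y)|\le6ae^{-\sigma}\}.
\]
This event is decreasing in both colors and is determined by the points in $\B_{2R}(x)$. By (S2) and Lemma \ref{lm:link}, its probability is at least $q:=1/(4e)$. Note that $11q>1$.

Let $x_0:=o$, and consider sequences $\gamma=(x_1,\dots,x_n)$ in $\Omega$ with $x_i\in x_{i-1}\mathcal S$. Their points are distinct by (S1). Put
\[
\mathsf k(\gamma):=\prod_{i=1}^n\mathsf k(x_{i-1},x_i),\qquad E(\gamma):=\bigcap_{i=1}^nE(x_{i-1},x_i),\qquad P(\gamma):=\PP(E(\gamma))\ge q^n,
\]
where the inequality is Harris--FKG. Call $\gamma$ \emph{good} if it consists of black points and $E(\gamma)$ holds for the configuration $(Y^\bullet\setminus\gamma,Y^\circ)$. A good sequence is a path in $\mathcal G_\Omega$. Define
\[
M_n:=\sum_{\gamma\text{ good}}\frac{\mathsf k(\gamma)}{\beta^nP(\gamma)}.
\]
The Mecke equation gives $\EE M_n=1$. We show that $\sup_n\EE M_n^2<\infty$.

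Let $\gamma$ and $\gamma'$ be good, and suppose that they agree up to index $k<n$ and differ at index $k+1$. By (S1), the only point of $\gamma$ in $x_k\mathcal S$ is $x_{k+1}$. So $x'_{k+1}\in Y^\bullet\setminus\gamma$, and goodness of $\gamma$ gives
\begin{equation}\label{eq:split}
|\chi(x_k^{-1}x_{k+1})-\chi(x_k^{-1}x'_{k+1})|>6ae^{-\sigma}.
\end{equation}
By \eqref{eq:cocycle} and (S1), all later steps of either path change $\chi(x_k^{-1}\,\cdot\,)$ by at most $a\sum_{l\ge1}e^{-l\sigma}\le2ae^{-\sigma}$ in total. Using \eqref{eq:cocycle} once more, we obtain for $j>k$ that
\[
|\chi(x_j'^{-1}x_i)|\ge2ae^{(j-k-1)\sigma}\quad\text{if }i>k,\qquad s(x_j'^{-1}x_i)\ge(j-k)\sigma\quad\text{if }i\le k.
\]
In particular, $\gamma\cup\gamma'$ has $2n-k$ distinct points. Moreover, $\chi$ and $s$ are bounded on $\B_{4R}$. So there is $n_0$, depending only on $X,R,a,\sigma$, such that $d(x_i,x_j')\ge4R$ for all $i$ and all $j\ge k+n_0$.

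Now fix deterministic sequences $\gamma,\gamma'$ that split at $k$ and satisfy \eqref{eq:split}. The event $E':=\bigcap_{k+n_0\le j<n}E(x_j',x_{j+1}')$ is independent of $E(\gamma)$, and $P(\gamma')\ge q^{k+n_0}\PP(E')$ by Harris--FKG. Hence
\[
\PP(E(\gamma)\cap E(\gamma'))\le q^{-k-n_0}P(\gamma)P(\gamma').
\]
This also holds for $\gamma=\gamma'$ with $k=n$. Apply the Mecke equation to the $2n-k$ points of $\gamma\cup\gamma'$. The added points can only destroy the decreasing events $E(\gamma)$ and $E(\gamma')$, so
\[
\EE M_n^2\le\sum_{k=0}^nq^{-k-n_0}\beta^{-k}\int\mathsf k(x_1,\dots,x_k)^2\,dx_1\cdots dx_k\le q^{-n_0}e^{2\|g\|_\infty}\sum_{k\ge0}(11q)^{-k}.
\]
In the last step we applied \eqref{eq:kernel} to one of the two factors $\mathsf k(x_1,\dots,x_k)$.

Thus $\inf_n\PP(M_n>0)>0$. With positive probability, then, $\mathcal G_\Omega$ contains arbitrarily long self-avoiding paths that start in the finite set $Y^\bullet\cap\mathcal S$.
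\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{main:pc}]
Take $\mathcal S:=\mathcal D_{2R-2}$ and $\beta:=11/\vol(\mathcal S)$, and let $\alpha$ be any simple root. On $\mathcal S$ we have $|\chi|\le C$ and $s=-2R\alpha(\hat\rho)+O(\sqrt R)$. So (S1) holds with $a=C$ and $\sigma=\frac32R\alpha(\hat\rho)$. The set in (S2) is a fraction $O(e^{-\sigma})$ of $\mathcal S$, so (S2) holds too. Apply Proposition \ref{pr:paths} with $\Omega=X$, $g=0$ and $\mathsf k(x,\cdot)$ uniform on $x\mathcal S$. This gives $p_c(\lambda)\lesssim1/(\lambda V(2R))$, and \eqref{eq:double} and \eqref{eq:R} finish the proof.
\end{proof}

\section{Steps along a horosphere}\label{sec:steps}

In this section, we assume $r\ge2$ and construct a step set that allows a path to stay between two level sets of $h$.

\begin{proposition}[Horospherical steps]\label{pr:steps}
There are $\delta,c>0$ such that for every large $R$ there is a Borel set $\mathcal S\subset\B_{2R-2}$ with the following properties.
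\begin{itemize}
\item[(i)] The image of $\vol|_{\mathcal S}$ under $h$ has a density $f$ with $f(u)\ge c\,\Lambda(2R)e^{-u}/R$ for $|u|\le\delta R$.
\item[(ii)] $\mathcal S$ is a step set for every $\beta$ with $\beta\Lambda(2R)\le e^{cR}$.
\end{itemize}
\end{proposition}

\subsection{Choice of the root}
Let $\mathbb Q_T$ be the probability measure $\Lambda(T)^{-1}e^h\vol|_{\B_T}$. The limit in the next lemma is a Duistermaat--Heckman measure. We derive the properties we need from Harish-Chandra's expansion.

\begin{lemma}\label{lm:limit}
As $T\to\infty$, the law of $H/T$ under $\mathbb Q_T$ converges weakly to an absolutely continuous probability measure $\eta$ on $\fa$. It is invariant under $W$ and under $H\mapsto-H$.
\end{lemma}

\begin{proof}
These laws are supported in the unit ball. Their characteristic functions are
\[
\nu\mapsto\Lambda(T)^{-1}\int_{\B_T}\varphi_{\nu/T},
\]
which are $W$-invariant and even. Put $\varpi(\nu):=\prod_{\alpha\in\Sigma_0^+}i\alpha(\nu)$, so that $\varpi(w\nu)=\det(w)\varpi(\nu)$. By \cite[Chapter IV, \S\S5--6]{H84}, for $\nu\in\fa$ with $\varpi(\nu)\ne0$,
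\[
e^{\rho(\mu)}\varphi_\nu(e^\mu)=\sum_{w\in W}\mathbf c(w\nu)\,e^{i\langle w\nu,\mu\rangle}(1+o(1))\qquad\text{as }\min_{\alpha\in\Sigma_0^+}\alpha(\mu)\to\infty.
\]
The error terms are uniform in $\nu$, and $\varpi(\nu)\mathbf c(\nu)$ tends to a limit $b_0\ne0$ as $\nu\to0$. Hence, for fixed $\nu$ with $\varpi(\nu)\ne0$ and for $\mu=T\hat\rho+o(T)$,
\[
T^{-m}e^{\rho(\mu)}\varphi_{\nu/T}(e^\mu)\longrightarrow\psi(\nu):=\frac{b_0}{\varpi(\nu)}\sum_{w\in W}\det(w)\,e^{i\langle w\nu,\hat\rho\rangle}.
\]
The remaining $\mu$ contribute $o(\Lambda(T))$ to the integral, because $|\varphi_{\nu/T}|\le\Xi$. By \eqref{eq:Anker}, the characteristic function at $\nu$ is therefore $c_T\psi(\nu)+o(1)$, where $c_T\asymp1$ does not depend on $\nu$. So all subsequential limits are proportional, and being probability measures they are equal. Call the limit $\eta$.

The formula for $\psi$ shows that the distribution $\eta':=\big(\prod_{\alpha\in\Sigma_0^+}\partial_\alpha\big)\eta$ is a finite linear combination of point masses. Let $E$ be the image of Lebesgue measure on $[0,\infty)^m$ under $(t_\alpha)\mapsto\sum t_\alpha\alpha$. It is locally finite because the positive roots lie in an open half-space. It is absolutely continuous because they span $\fa$. Since $\big(\prod\partial_\alpha\big)E=\delta_0$, we have $\eta=E*\eta'$, which is absolutely continuous.
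\end{proof}

\begin{lemma}\label{lm:root}
There are a simple root $\alpha$ and $\kappa>0$ such that, in the coordinates of Section \ref{sec:levi} and for all large $T$,
\[
\mathbb Q_T\big(\kappa T\le\tfrac2Q\rho(Z)\le\ell-\kappa T\big)\ge\kappa.
\]
\end{lemma}

\begin{proof}
For a simple root $\alpha$, let $O_\alpha$ be the open set of all $H=Z+sH_\alpha\in\fa$ with $0<\frac2Q\rho(Z)<|s|$. We claim that the sets $\pm wO_\alpha$, over all $w\in W$ and all simple $\alpha$, cover Lebesgue almost all of $\fa$.

Take a generic $H$. The functional $\rho$ is positive at the dominant point of the orbit $WH$ and negative at the antidominant point. These two points are joined by a chain of simple reflections. So there are $w$ and a simple $\alpha$ such that $wH=Z+sH_\alpha$ satisfies $\rho(Z+sH_\alpha)>0>\rho(Z-sH_\alpha)$. Thus $\frac2Q|\rho(Z)|<|s|$. Since $r\ge2$, the functional $\rho$ does not vanish identically on $\ker\alpha$, so $\rho(Z)\ne0$ for generic $H$. Hence $wH$ or $-wH$ lies in $O_\alpha$, which proves the claim.

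By Lemma \ref{lm:limit}, $\eta(O_\alpha)>0$ for some $\alpha$. For small $\kappa$, the open set $\{\kappa<\frac2Q\rho(Z)<|s|-\kappa\}$ then has $\eta$-measure greater than $\kappa$. We conclude by weak convergence and $\ell\ge|s|$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:steps}}
Fix $\alpha$ and $\kappa$ from Lemma \ref{lm:root}. Let $\delta>0$ be small compared with $\kappa$, and let $R$ be large depending on $\delta$. The constants in terms $O(\delta R)$ do not depend on $\delta$.

\medskip\noindent\emph{Step 1} (Projection). The image of $\vol|_{\B_T}$ under $x\mapsto(Z,x_\alpha)$ has density
\[
F_T:=e^{-2\rho(Z)}\,\big|\{n'\in N':n'e^Zx_\alpha\in\B_T\}\big|
\]
with respect to $dZ\,dx_\alpha$. By $K_\alpha$-invariance, $F_T$ is a function of $(Z,\ell)$ only. Since
\[
d(n'e^Zx_\alpha,n'e^{\tilde Z}\tilde x_\alpha)\le|Z-\tilde Z|+d(x_\alpha,\tilde x_\alpha),
\]
we have
\begin{equation}\label{eq:smooth}
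F_T(Z,\ell)\lesssim F_{T+1+t/|\alpha|}(\tilde Z,\tilde\ell)\qquad\text{whenever }|Z-\tilde Z|\le1\text{ and }|\ell-\tilde\ell|\le t.
\end{equation}
Put $\Phi_T(Z,\ell):=F_T(Z,\ell)\,e^{\rho(Z)+Q\ell/2}$. For $\ell\ge1$, the sphere with parameter $\ell$ in $X_\alpha$ has area $\asymp e^{Q\ell}$. By \eqref{eq:Anker} applied to $X_\alpha$, the mean of $e^{Qs/2}$ over it is $\asymp\ell e^{-Q\ell/2}$. So under $e^h\vol|_{\B_T}$, the pair $(Z,\ell)$ has density $\asymp\ell\,\Phi_T(Z,\ell)$ on $\{\ell\ge1\}$. Integrating \eqref{eq:smooth} over a unit box now gives
\begin{equation}\label{eq:sup}
\Phi_{2R-2}(Z,\ell)\lesssim\Lambda(2R)\qquad\text{for }\ell\ge1.
\end{equation}

\medskip\noindent\emph{Step 2} (Definition of $\mathcal S$). Let $T:=2R-3-C_1/|\alpha|$, where $C_1$ is a constant fixed in Step 3. On $\B_T$ we have $|Z|,\ell\lesssim R$. By Lemma \ref{lm:root} and the pigeonhole principle, there is a point $(Z_0,\ell_0)$ with
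\[
\kappa R\le s_0:=\tfrac2Q\rho(Z_0)\le\ell_0-\kappa R
\]
such that the box $\mathcal R:=\{|Z-Z_0|\le\delta R,\ |\ell-\ell_0|\le\delta R\}$ has $\mathbb Q_T$-probability at least $c(\delta)>0$. By Step 1, after decreasing $c(\delta)$,
\begin{equation}\label{eq:box}
\int_{\mathcal R}\Phi_T\,dZ\,d\ell\ge c(\delta)\,\Lambda(2R)/R.
\end{equation}
Define
\[
\mathcal S:=\{x\in\B_{2R-2}:\ |Z-Z_0|\le\delta R,\ |\ell-\ell_0|\le2\delta R,\ |h|\le\delta R\}.
\]
The conditions on $Z$ and $h$, together with \eqref{eq:cocycle}, imply $s=-s_0+O(\delta R)$.

\medskip\noindent\emph{Step 3} (Proof of (i)). Fix $u$ with $|u|\le\delta R$, and put $s:=\frac2Q(u-\rho(Z))$. Then
\[
f(u)=\frac2Q\int_{|Z-Z_0|\le\delta R}e^{-Qs}\int F_{2R-2}(Z,\ell)\,\mathbf 1\{|\ell-\ell_0|\le2\delta R\}\,d\chi\,d\zeta\,dZ,
\]
where $\ell=\ell(\chi,\zeta,s)$. For $(Z,t)\in\mathcal R$, consider the shell
\[
A_t:=\big\{(\chi,\zeta):\ \tfrac12e^{(t+s)/2}\le|\chi|\le e^{(t+s)/2},\ |\zeta|\le e^{t+s}\big\},
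\]
which has measure $\asymp e^{Q(t+s)/2}$. Since $\delta$ is small, $t\ge|s|$. So \eqref{eq:dist} gives $|\ell-t|\le C_1$ on $A_t$, for a constant $C_1$ depending only on $X$. By \eqref{eq:smooth}, $F_{2R-2}(Z,\ell)\gtrsim F_T(Z,t)$ on $A_t$. Each $(\chi,\zeta)$ lies in $A_t$ for a set of $t$ of length at most $2\log2$. Therefore
\[
f(u)\gtrsim\int_{\mathcal R}e^{-Qs}e^{Q(t+s)/2}F_T(Z,t)\,dZ\,dt=e^{-u}\int_{\mathcal R}\Phi_T(Z,t)\,dZ\,dt,
\]
and (i) follows from \eqref{eq:box}.

\medskip\noindent\emph{Step 4} (Proof of (ii)). By \eqref{eq:dist}, on $\mathcal S$ we have
\[
|\chi|,\ |\zeta|^{1/2}\le a:=e^{(\ell_0-s_0)/2+C\delta R}.
\]
So (S1) holds with $\sigma:=\frac34s_0$. By \eqref{eq:sup}, on $\mathcal S$ we also have
\[
F_{2R-2}\le\Lambda(2R)\,e^{-Q(s_0+\ell_0)/2+O(\delta R)}.
\]
We integrate this over the set in (S2). The variables $Z$ and $s$ range over a set of measure $O(R^r)$, the volume factor is $e^{-Qs}=e^{Qs_0+O(\delta R)}$, and $(\chi,\zeta)$ ranges over a set of measure $O(a^Qe^{-\sigma})$. Hence the set in (S2) has volume at most
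\[
\Lambda(2R)\exp\Big(-\tfrac Q2(s_0+\ell_0)+Qs_0+\tfrac Q2(\ell_0-s_0)-\sigma+O(\delta R)\Big)=\Lambda(2R)\,e^{-\sigma+O(\delta R)}.
\]
For small $\delta$ this is at most $\Lambda(2R)e^{-\kappa R/2}$, which proves (ii). \qed

\section{Long-range order from percolation in a slab}\label{sec:LRO}

In this section, we complete the proof of Theorem \ref{main}(i).

\begin{proposition}[Slab percolation implies long-range order]\label{pr:slab}
Let $b>0$ and $\Omega:=\{0\le h\le b\}$. If $\mathcal G_\Omega$ has an infinite component with positive probability, then there is long-range order.
\end{proposition}

\begin{proof}
The group $U:=\ker h=N\exp(\rho^\perp)$ is closed and non-compact. It is solvable, hence amenable. It is unimodular because $e^H$ acts on its Lie algebra with determinant $e^{2\rho(H)}$. Put $I:=\{e^{\tau\hat\rho}:0\le\tau|\rho|\le b\}$. Multiplication identifies $U\times I$ with $\Omega$, and $\vol(FI)$ is a fixed multiple of the Haar measure $|F|$ for $F\subset U$. In this proof, constants may depend on all parameters.

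\medskip\noindent\emph{Step 1} (Uniqueness in the slab). The law of $\mathcal G_\Omega$ is $U$-invariant and ergodic. So its number of infinite components is almost surely a constant $k\ge1$. We show that $k=1$.

Given $M$, modify the configuration as follows. Insert finitely many independent black points, each uniform on a small subset of $\Omega$ of positive volume. Since $\Omega$ is connected, these subsets can be chosen so that the new points join any two points of $\Omega\cap\B_M$ by steps shorter than $R$. Then delete the white points in a ball so large that all these steps become links. The modified law is absolutely continuous with respect to the original one. The modification adds finitely many vertices and edges, removes none, and merges all components that meet $\B_M$. Taking $M$ large rules out $1<k<\infty$.

Suppose that $k=\infty$. Call a finite connected set of vertices a \emph{fork} if deleting it from its component leaves at least three infinite pieces. Apply the modification with a ball that meets three infinite components with positive probability. In the merged component, any finite connected set containing its new vertices and the endpoints of its new edges is a fork. So there is $M$ such that $\B_M$ contains a fork with probability $\vartheta>0$.

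Choose a compact set $\mathcal C\subset U$ such that $\mathcal CI$ contains all points of $\Omega$ within distance $M+2R$ of $I$. Given $\eps>0$, amenability and unimodularity provide a compact $F\subset U$ with $|F|>0$ and $|F\mathcal C\setminus F|\le\eps|F|$. Take a maximal family $u_1,\dots,u_n\in F$ such that the balls $\B_M(u_i)$ are disjoint. Then $n\ge c|F|$, with $c$ independent of $F$. Let $\mathcal V$ be the set of vertices in $FI\cup\bigcup_i\B_M(u_i)$. Its outer vertex boundary $\partial\mathcal V$ lies in $F\mathcal CI\setminus FI$, so $\EE|\partial\mathcal V|\le C\eps|F|$.

In each ball $\B_M(u_i)$ that contains a fork, contract one fork to a vertex. These forks are disjoint and connected, so each becomes a vertex whose deletion leaves at least three infinite pieces. Consider the finite graph formed by the edges that meet $\mathcal V$, and take a minimal subgraph preserving all its connections between vertices of $\partial\mathcal V$. This is a forest with leaves in $\partial\mathcal V$, in which each contracted fork has degree at least three. Hence there are at most $|\partial\mathcal V|$ contracted forks. Taking expectations gives $\vartheta c|F|\le C\eps|F|$, which is false for small $\eps$. Thus $k=1$.

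\medskip\noindent\emph{Step 2} (Long-range order along $U$). For $u\in U$, let $A_u$ be the event that an infinite component of $\mathcal G_\Omega$ meets $\B_M(u)$ and that $\B_{3M}(u)$ has no white point. Both conditions are increasing in $Y^\bullet$ and decreasing in $Y^\circ$. By Harris--FKG, $\PP(A_u)=\PP(A_o)>0$ for large $M$. On $A_u$ we have $\B_M(u)\subset\omega$. By Step 1 and Harris--FKG,
\[
\PP(o\leftrightarrow u)\ge\PP(A_o\cap A_u)\ge\PP(A_o)^2\qquad\text{for all }u\in U.
\]

\medskip\noindent\emph{Step 3} (All directions). Let $y\in X$. The orbit $Ky$ is connected. It contains $e^\mu$ and $e^{w_0\mu}$ for some $\mu\in\overline{\fa^+}$, where $w_0$ is the longest element of $W$. The values of $h$ at these points are $\rho(\mu)$ and $-\rho(\mu)$, so $Ky$ meets $U$. By $K$-invariance, $\PP(o\leftrightarrow y)\ge\PP(A_o)^2$. Transitivity of $G$ finishes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}(i)]
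Take $\mathcal S,f,\delta,c$ from Proposition \ref{pr:steps}, and put $\Omega:=\{0\le h\le\delta R\}$. For $x,y\in\Omega$, define
\[
\mathsf k(x,y):=\frac{\mathbf 1\{y\in x\mathcal S\}}{\delta R\,f(h(y)-h(x))}.
\]
By the definition of $f$, the function $\mathsf k(x,\cdot)$ is a probability density on $\Omega$, under which $h(y)$ is uniform on $[0,\delta R]$. By Proposition \ref{pr:steps}(i),
\[
\mathsf k(x,y)\le\frac{e^{h(y)-h(x)}}{c\,\delta\,\Lambda(2R)}.
\]
Choose $p$ so that $\beta=p\lambda=11/(c\delta\Lambda(2R))$. Then \eqref{eq:kernel} holds with $g=h$, which is bounded on $\Omega$. For small $\lambda$, Proposition \ref{pr:steps}(ii) shows that $\mathcal S$ is a step set. Propositions \ref{pr:paths} and \ref{pr:slab} give long-range order. By Theorem \ref{thm:LRO}, \eqref{eq:double} and \eqref{eq:R},
\[
p_u(\lambda)\le p\asymp\frac1{R^m\,\lambda V(R)}\asymp\frac1{L^m\log L}.\qedhere
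\]
\end{proof}

\section{Non-vanishing thresholds in rank one}\label{sec:rankone}

In this section, we prove Theorem \ref{main}(ii). Let $r=1$. Scaling the metric changes $\lambda$ only by a constant factor, so we may assume that the simple root has $|\alpha|=1$, and that $\lambda\le1$. Write $(n,s)$ for $ne^{sH_\alpha}$. Let $d_N$ be a left-invariant metric on $N$ that is multiplied by $e^s$ under conjugation by $e^{sH_\alpha}$, for instance the Cygan metric. Put $|n|:=d_N(1,n)$. Then $|n|^2\asymp|\chi|^2+|\zeta|$, so \eqref{eq:dist} and left-invariance give
\begin{equation}\label{eq:halfspace}
e^{d((n,s),(n',s'))}\asymp e^{|s-s'|}+e^{-s-s'}d_N(n,n')^2.
\end{equation}

Let $\mathcal C:=\{(n,s):|n|\le5\}$ and $\eps:=e^{-3}$. For $\mathcal E\in\{\mathcal C,X\}$, let $Y_{\mathcal E}$ be the set of nuclei in $\mathcal E$, and let $\omega_{\mathcal E}\subset X$ be the black region of the Voronoi tessellation generated by $Y_{\mathcal E}$ alone.

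\begin{claim}[Localization]\label{cl:local}
For $\mathcal E\in\{\mathcal C,X\}$, there is an event $\mathsf N_{\mathcal E}$ of probability at most $C_2p$ outside which the following holds. If $z=(n,s)\in\omega_{\mathcal E}$ with $|n|\le4$ and $s\le0$, and if $y=(n',s')\in Y_{\mathcal E}$ is a black nucleus nearest to $z$, then $s<-3$ and $d_N(n,n')<\eps$.
\end{claim}

\begin{proof}
Suppose that the conclusion fails for $z$ and $y$. Put $w:=(n,\max\{s,-3\})$, so that $d(o,w)\le C$. We have
\[
d(z,y)\ge d(z,w)+d(w,y)-C.
\]
This is trivial if $s\ge-3$, since then $w=z$. Otherwise $d_N(n,n')\ge\eps$, and it follows from \eqref{eq:halfspace}, because
\[
e^{d(w,y)}\asymp e^{s'}+e^{-s'}d_N(n,n')^2\lesssim e^{s}e^{d(z,y)}\qquad\text{and}\qquad d(z,w)=-3-s.
\]
On the other hand, $d(z,y)=d(z,Y_{\mathcal E})\le d(z,w)+d(w,Y_{\mathcal E})$. It follows that $d(o,y)\le\varrho+C_3$ for a constant $C_3$, where $\varrho:=d(o,Y_{\mathcal E})$.

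Let $\mathsf N_{\mathcal E}$ be the event that some black point of $Y_{\mathcal E}$ lies within distance $\varrho+C_3$ of $o$. Put $v(T):=\vol(\mathcal E\cap\B_T)$. Then $v(T)\asymp e^{QT}$ for large $T$, so $v(T+C_3)\lesssim1+v(T)$ for all $T$. The variable $\lambda v(\varrho)$ is standard exponential. Given $\varrho$, the other nuclei form a Poisson process on $\mathcal E\setminus\B_\varrho$. So the expected number of nuclei within distance $\varrho+C_3$ of $o$ is at most $1+\lambda\,\EE v(\varrho+C_3)\lesssim1$. Each of them is black with probability $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\mathsf A_M$ be the event that $\omega_{\mathcal C}$ contains a path inside $\{|n|\le4,\ -M\le s\le0\}$ from $\{|n|\le1\}$ to $\{|n|=4\}$. For $x\in S$, the translated event $x\mathsf A_M$ has the same probability and is determined by the nuclei in $x\mathcal C$. By Claim \ref{cl:local}, $\PP(\mathsf A_M)\le C_2p$ for $M\le3$.

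Let $M>3$. For $i\in\{2,3\}$, fix a finite $\eps$-dense subset $\mathcal P_i$ of the sphere $\{|n|=i\}\subset N$. Suppose that $\mathsf A_M$ occurs and $\mathsf N_{\mathcal C}$ does not. Then the crossing path lies in $\{s<-3\}$. For each $i$, its $N$-coordinate comes within $\eps$ of some $n_i\in\mathcal P_i$. Follow the path from there until its $N$-coordinate first has distance $4\eps$ from $n_i$. Put $x_i:=(n_i,-3)$. By Claim \ref{cl:local}, every point of this subpath has a nearest black nucleus in
\[
x_i\mathcal C=\{(n,s):d_N(n,n_i)\le5\eps\}\subset\mathcal C.
\]
The subpath therefore stays black when all nuclei outside $x_i\mathcal C$ are removed, and so $x_i\mathsf A_{M-3}$ occurs. Since $d_N(n_2,n_3)\ge1>10\eps$, the sets $x_2\mathcal C$ and $x_3\mathcal C$ are disjoint. By independence, with $C_4:=|\mathcal P_2||\mathcal P_3|$,
\[
\PP(\mathsf A_M)\le C_2p+C_4\,\PP(\mathsf A_{M-3})^2.
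\]
Let $p\le1/(4C_2C_4)$. Induction gives $\PP(\mathsf A_M)\le2C_2p$ for all $M$.

Now let $\mathsf A$ be the event that $\omega=\omega_X$ contains a path from $\{|n|\le1,\ s\le-1\}$ to the complement of $\{|n|<4,\ s<0\}$. Stop such a path when it first reaches that complement. Outside $\mathsf N_X$, Claim \ref{cl:local} shows that it ends on $\{|n|=4\}$, and that all its points have a nearest black nucleus in $\mathcal C$. So one of the nested events $\mathsf A_M$ occurs. Hence $\PP(\mathsf A)\le3C_2p<1$.

Put $g:=e^{H_\alpha}$. A black path from $o$ to $g^k=(1,k)$ witnesses each of the events $g^j\mathsf A$ for $1\le j\le k$. By the ergodic theorem, $\PP\big(\bigcap_{j\ge1}g^j\mathsf A\big)=0$, and so $\PP(o\leftrightarrow g^k)\to0$. Theorem \ref{thm:LRO} gives $p_u(\lambda)\ge1/(4C_2C_4)$.
\end{proof}

\section{Closing remarks}\label{sec:closing}

Theorem \ref{main} determines $p_u(\lambda)$ only up to constant factors. Both halves of the proof lose a constant in the radius at which cells become adjacent, and the upper bound uses only a fixed fraction of the available steps. We do not know the answer to the following.

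\begin{question}
Let $r\ge2$. Does $p_u(\lambda)\,(\log\frac1\lambda)^m\log\log\frac1\lambda$ converge as $\lambda\to0$, and if so, what is the limit?
\end{question}

The factor $\log\log\frac1\lambda$ comes from the polynomially many trials in Lemma \ref{lm:link}, and the exponent $m$ comes from \eqref{eq:Anker}. Both have analogues on products of trees, where the threshold is known to vanish \cite{DGKRW25}.

\begin{question}
What is the order of the uniqueness threshold of Bernoulli-Voronoi percolation on products of regular trees, and on higher rank Euclidean buildings?
\end{question}

\end{document}
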